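\documentclass[a4paper,11pt]{article}

\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{titlesec}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\newtheorem{prob}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{defin}[theorem]{Definition}

\titleformat{\section}[hang]{\scshape\large\bfseries\filcenter}{\S\thesection}{4pt}{}
\allowdisplaybreaks

\newcommand{\F}{\mathbb{F}}
\newcommand{\ex}{\mathop{\mathbb{E}}}
\newcommand{\id}{\mathbf{1}}
\newcommand{\VC}{\operatorname{VC}}

\begin{document}

\begin{center}\Large\bfseries\scshape
An Erd\H{o}s--Hajnal theorem for affine subspaces of $\F_2^n$
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We prove that a function $\F_2^n\to\{0,1\}$ which omits a single pattern $\F_2^m\to\{0,1\}$ among its affine restrictions is constant on an affine subspace of dimension $n^{c}$, where $c=c(m)>0$. For arbitrary functions the correct order is $\log n$. The proof rests on a local inverse theorem for Gowers inner products, valid in every order and every characteristic, in which the main error is multiplicative and the dependence on the density is polylogarithmic. We also obtain an asymptotically sharp counting lemma for sets that meet every affine subspace of a given dimension, and an Erd\H{o}s--Hajnal theorem for subsets of $\F_p^n$ of bounded $\VC_k$-dimension, for all $k$ and $p$.
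\end{abstract}

\section{Introduction}

We start with the averages on which the paper is built. Throughout, $p$ is a prime and $G=\F_p^n$. For $\omega\in\{0,1\}^m$ and $h\in G^m$ we write $\omega\cdot h=\omega_1h_1+\dots+\omega_mh_m$.

\begin{defin}
Let $f_\omega\colon G\to\mathbb{R}$ be given for $\omega\in\{0,1\}^m$, and let $H\colon G^m\to[0,1]$. The \emph{Gowers inner product with weight $H$} is
\[\langle (f_\omega)\rangle_H=\ex_{x\in G,\,h\in G^m}H(h)\prod_{\omega\in\{0,1\}^m}f_\omega(x+\omega\cdot h).\]
If $H=1$ and every $f_\omega$ equals $f$, this is $\|f\|_{\mathsf{U}^m}^{2^m}$, where $\|\cdot\|_{\mathsf{U}^m}$ is the Gowers uniformity norm~\cite{Gow}.
\end{defin}

Bounded functions with large uniformity norm correlate with polynomial phases, by theorems of Bergelson, Tao and Ziegler~\cite{BTZ,TZ}. In low characteristic the polynomials have to be non-classical. Quantitative versions are due to Gowers and Mili\'cevi\'c~\cite{GM} in high characteristic, to Tidor~\cite{Tid} for $\mathsf{U}^4$ in low characteristic, and to Mili\'cevi\'c~\cite{M56} for $\mathsf{U}^5$ and $\mathsf{U}^6$ in $\F_2^n$. Recently, Green and Peluse~\cite{GP} obtained polynomial bounds for $\mathsf{U}^4$, and Mili\'cevi\'c~\cite{MQP} obtained quasipolynomial bounds for all orders in high characteristic.

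The main step of~\cite{MQP} holds for every prime, and we shall use it. A map $\gamma$ from a set $X\subseteq G^s$ to a vector space is a \emph{Freiman multihomomorphism} if it respects all additive quadruples of $X$ in which only one coordinate varies. A map on $G^s$ is \emph{multiaffine} if it is affine in each variable separately. Logarithms are to base $2$.

\begin{theorem}[Mili\'cevi\'c~\cite{MQP}]\label{multihom}
For every prime $p$ and every $s\geq1$ there is a constant $C$ with the following property. Let $V$ be a finite-dimensional vector space over $\F_p$, let $\sigma\in(0,1/2]$, and let $\gamma\colon X\to V$ be a Freiman multihomomorphism on a set $X\subseteq G^s$ of density at least $\sigma$. Then some multiaffine map $G^s\to V$ agrees with $\gamma$ at $2^{-(2\log(1/\sigma))^C}|G|^s$ or more points.
\end{theorem}

One of the purposes of the inverse theory in $\F_2^n$ is to understand the functions that obey a local, affine-invariant constraint. The weakest constraint of this kind forbids one pattern. We say that a function $f$ on $\F_2^n$ \emph{omits} a function $P$ on $\F_2^m$ if there is no injective affine map $\phi\colon\F_2^m\to\F_2^n$ with $f\circ\phi=P$.

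Every Boolean function on $\F_2^n$ is constant on an affine subspace of dimension $(1-o(1))\log n$, and a random function shows that this is best possible. In analogy with the conjecture of Erd\H{o}s and Hajnal for graphs~\cite{EH}, one expects a single forbidden pattern to raise the logarithm to a power.

\begin{prob}\label{problem}
Suppose that $f\colon\F_2^n\to\{0,1\}$ omits a fixed pattern. Must $f$ be constant on an affine subspace of dimension $n^{\Omega(1)}$?
\end{prob}

The answer is known to be positive for two important classes. Polynomials of degree $d\geq2$ are constant on affine subspaces of dimension $\Omega_d(n^{1/(d-1)})$; see Cohen and Tal~\cite{CT}. For sets of bounded VC-dimension, the regularity lemma of Alon, Fox and Zhao~\cite{AFZ} gives dimension $\Omega(n)$. Chun, Douthitt, Ge, Huynh, Kroeker and Nelson~\cite{Chun} formulated an Erd\H{o}s--Hajnal conjecture for colourings of projective geometries. They proved it for patterns on the three points of a binary line, using the work of Kelley and Meka~\cite{KM}, and in a few other small cases. For a general pattern in Problem~\ref{problem}, we know of no earlier bound that is larger than logarithmic.

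Iterating an inverse theorem in the usual way does not help, even if its bounds are polynomial. A colour class can meet every $N$-dimensional affine subspace and still have density close to $2^{-N}$, so the errors have to be exponentially small in $N$. An energy increment argument with this accuracy may use exponentially many polynomials, which again leaves $N=O(\log n)$.

Our main result solves Problem~\ref{problem}. It allows any number of colours, and it needs only a forbidden \emph{linear} pattern, as in~\cite{Chun}.

\begin{theorem}\label{main}
For every $k\geq1$ there are $c>0$ and $n_0$ such that the following holds for $n\geq n_0$. Let $\chi_0$ be a colouring of $\F_2^k\setminus\{0\}$ and let $\chi$ be a colouring of $\F_2^n\setminus\{0\}$. Suppose that there is no injective linear map $\phi\colon\F_2^k\to\F_2^n$ with $\chi\circ\phi=\chi_0$. Then there is an affine subspace $W\subseteq\F_2^n\setminus\{0\}$ of dimension at least $n^c$ on which $\chi$ misses one of the colours used by $\chi_0$.
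\end{theorem}

The conjecture of~\cite{Chun} asks for a linear subspace in place of $W$. We do not prove that stronger statement, and we return to it in the concluding remarks.

\begin{corollary}\label{boolean}
For every $m\geq1$ there is $c>0$ such that, for large $n$, every $f\colon\F_2^n\to\{0,1\}$ which omits some $P\colon\F_2^m\to\{0,1\}$ is constant on an affine subspace of dimension at least $n^c$.
\end{corollary}

Thus the phenomenon known for polynomials of bounded degree holds in \emph{every} proper class of Boolean functions that is closed under affine restrictions. Equivalently, an affine disperser for dimension $n^{o(1)}$ contains every pattern of bounded size. Theorem~\ref{main} comes from the following counting lemma, in which the hypothesis is one-sided and the sets may be very sparse.

\begin{theorem}\label{counting}
For every $k\geq1$ there is $C$ such that the following holds whenever $N\geq1$, $\varepsilon\in(0,1/2]$ and $n\geq(2N/\varepsilon)^C$. For each non-zero $v\in\F_2^k$, let $A_v\subseteq\F_2^n$ have density at least $\beta_v\geq0$ in every affine subspace of dimension $N$. Then a uniformly random linear map $\phi\colon\F_2^k\to\F_2^n$ satisfies
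\[\mathbb{P}\big(\phi(v)\in A_v\text{ for all }v\neq0\big)\geq(1-\varepsilon)\prod_{v\neq0}\beta_v.\]
\end{theorem}

The product on the right is the count for independent random sets, so it cannot be improved in general.

The method also works in odd characteristic for patterns of product type. Following Terry and Wolf~\cite{TW}, a set $A\subseteq G$ has \emph{$\VC_k$-dimension at least $d$} if there are elements $a_{i,l}\in G$, for $i\in[k]$ and $l\in[d]$, such that for every $E\subseteq[d]^k$ some $b\in G$ satisfies
\[b+a_{1,j_1}+\dots+a_{k,j_k}\in A\iff(j_1,\dots,j_k)\in E.\]
The case $k=1$ is the setting of~\cite{AFZ}, and the case $k=2$ is studied in~\cite{TW}. The exponent in the next theorem does not depend on $d$, and the homogeneous subspaces cover almost all of the space.

\begin{theorem}\label{vc}
For every prime $p$ and every $k\geq1$ there is $C$ such that the following holds whenever $d,N\geq1$ and $n\geq(2dN)^C$. If $A\subseteq\F_p^n$ has $\VC_k$-dimension less than $d$, then all but at most $p^{n-N}$ points lie in an affine subspace of dimension $N$ which is contained in $A$ or disjoint from $A$.
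\end{theorem}

All these results follow from one inequality. We write $f\preceq_Ng$ if $\ex_{x\in W}f(x)\leq\ex_{x\in W}g(x)$ for every affine subspace $W$ of dimension $N$.

\begin{theorem}[Comparison theorem]\label{comparison}
For every prime $p$ and every $m\geq1$ there is $C$ such that the following holds whenever $N\geq1$, $\varepsilon,\eta\in(0,1/2]$ and $n\geq(2N\varepsilon^{-1}\log(1/\eta))^C$. Let $f_\omega,g_\omega\colon G\to[0,1]$ satisfy $f_\omega\preceq_Ng_\omega$ for all $\omega\in\{0,1\}^m$. Then for every $H\colon G^m\to[0,1]$,
\[\langle(f_\omega)\rangle_H\leq(1+\varepsilon)\langle(g_\omega)\rangle_H+\eta.\]
\end{theorem}

In the contrapositive, this is a local inverse theorem. If replacing functions changes a Gowers inner product by a constant factor, then the change is visible, with the correct sign, on an affine subspace of polynomial dimension. This remains true when the inner products are as small as $2^{-n^c}$.

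\medskip
\noindent\textbf{Outline of the proof.} We replace one function at a time, so we must deduce from
\[\ex_{x,h}H(h)\big(f-(1+\varepsilon)g\big)(x)\prod_{\omega\neq0}J_\omega(x+\omega\cdot h)\geq\eta\]
that $f$ has larger mean than $g$ on a large affine subspace. We induct on the number $m$ of directions.

Once $h_1,\dots,h_{m-1}$ are fixed, the expression involves three functions, evaluated at $x$, $x+h_m$ and $h_m$. The theory of Kelley and Meka lets us replace the last two by an affine subspace in the variable $x$, of polylogarithmic codimension. This subspace depends on $h_1,\dots,h_{m-1}$. We may assume that its defining frequencies belong to the large spectrum of a product of translates. Theorem~\ref{multihom} then makes them multiaffine in $h_1,\dots,h_{m-1}$.

Finally, we pass to a subspace of polynomial dimension on which these multiaffine conditions are automatic. What remains is an expression of the original shape with $m-1$ directions and a new weight. The weight $H$ is included in the statement so that this induction closes.

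\medskip
\noindent\textbf{Comparison with~\cite{M56} and~\cite{OAI}.} In~\cite{M56}, the main difficulty is to make a multilinear form symmetric, so that it can be integrated to a non-classical polynomial. Here the multilinear forms only have to vanish on a subspace, so no symmetry is needed and the characteristic plays no role. In exchange, we obtain a local statement and no global correlation.

One-sided comparison with a multiplicative error, proved by induction from a Kelley--Meka base case, is an idea from OpenAI's work on progressions in the integers~\cite{OAI}, where it is called shift comparison. Proposition~\ref{linear} should be regarded as a finite field form of the degree-one case of that result. The induction in~\cite{OAI} uses the global inverse theorem and the equidistribution of nilsequences, whereas ours uses no polynomial phases.

The splitting of a product of two sets into spread pairs follows Jaber, Liu, Lovett, Ostuni and Sawhney~\cite{JLLOS}. The passage from large Fourier coefficients to additive quadruples, and the idea of localizing until the top-order structure disappears, are due to Gowers~\cite{Gow}. Embedding a pattern one point at a time is the strategy of Erd\H{o}s and Hajnal~\cite{EH}.

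\section{Preliminaries}

\noindent\textbf{Notation.} Implicit constants may depend on $p$ and on the fixed orders $m$, $k$ and $s$, and on nothing else. We write $\ex_Tf$ for the mean of $f$ on $T$, and $L^q$ norms are taken with respect to the uniform probability measure. We put $e(t)=\exp(2\pi it/p)$ and $\hat f(\gamma)=\ex_xf(x)e(-\gamma\cdot x)$ for $\gamma\in G$. For real functions,
\[f*g(x)=\ex_yf(y)g(x-y),\qquad f\circ g(x)=\ex_yf(y)g(x+y).\]
If $A$ has density $\alpha>0$, then $\mu_A=\alpha^{-1}\id_A$. When we work inside an affine subspace, we identify it with a vector space by a translation.

\medskip
Besides Theorem~\ref{multihom} and Chevalley's theorem, we quote two results. The first is the almost-periodicity theorem that comes from the work of Croot and Sisask~\cite{CS} and Sanders~\cite{San}. It is a special case of~\cite[Theorem 3.2]{SS}; see also~\cite{BS}.

\begin{theorem}\label{periods}
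Let $A\subseteq G$ have density $\alpha>0$, let $S\subseteq G$ and let $\xi\in(0,1/2]$. There is a subspace $V$ of codimension at most $(\xi^{-1}\log(2/\alpha))^{O(1)}$ such that
\[\big|\mathbb{P}(a'-a+v\in S)-\mathbb{P}(a'-a\in S)\big|\leq\xi,\]
where $a,a'\in A$ and $v\in V$ are independent and uniform.
\end{theorem}

The second is a standard consequence of the polynomial Freiman--Ruzsa theorem of Gowers, Green, Manners and Tao~\cite{GGMT1,GGMT2}. It follows from~\cite[Proposition 1.4(1)]{GP} on fixing a suitable value of $y$.

\begin{theorem}\label{pfr}
Let $Y\subseteq G$, let $V$ be a finite-dimensional vector space over $\F_p$, and let $\gamma\colon Y\to V$. Suppose that for a proportion at least $\tau>0$ of the triples $(y,a,b)\in G^3$, the points $y,y+a,y+b,y+a+b$ lie in $Y$ and
\[\gamma(y)-\gamma(y+a)-\gamma(y+b)+\gamma(y+a+b)=0.\]
Then $\gamma$ agrees with an affine map on a set of density at least $(\tau/2)^{O(1)}$ in $G$.
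\end{theorem}

\begin{defin}
Let $A$ have relative density $\alpha>0$ in an affine subspace $T\supseteq A$. We say that $A$ is \emph{$(\delta,r)$-spread in $T$} if its relative density is at most $(1+\delta)\alpha$ in every affine subspace of $T$ of codimension at most $r$.
\end{defin}

The next lemma is the mixing theorem of Kelley and Meka~\cite{KM}. We include their argument, along the lines of~\cite{BS}, so that the reader can check that it applies when $p=2$.

\begin{lemma}[Kelley and Meka]\label{km}
There is $C_0=C_0(p)$ with the following property. Let $\delta\in(0,1/100]$, let $L\geq1$, let $q\geq2$ be an even integer and let $r\geq(qL/\delta)^{C_0}$. If $A,B\subseteq G$ have densities at least $2^{-L}$ and are $(\delta,r)$-spread in $G$, then $\|\mu_A*\mu_B-1\|_q\leq10\delta$.
\end{lemma}

\begin{proof}
Put $u=\mu_A-1$ and $v=\mu_B-1$. By the Cauchy--Schwarz inequality,
\[\|\mu_A*\mu_B-1\|_q^q=\sum_{\gamma_1+\dots+\gamma_q=0}\prod_{i\in[q]}\hat u(\gamma_i)\hat v(\gamma_i)\leq\|u\circ u\|_q^{q/2}\,\|v\circ v\|_q^{q/2}.\]
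By symmetry, it is enough to show that $\varphi=u\circ u=\mu_A\circ\mu_A-1$ satisfies $\|\varphi\|_q\leq\rho$, where $\rho=10\delta$. Suppose not, and let $Q$ be the least even integer with $Q\geq1000q/\rho^2$.

Since $\hat\varphi\geq0$, all moments of $\varphi$ are non-negative. Also $\ex\varphi^j\geq\rho^j$ for even $j\geq q$. A binomial random variable with parameters $Q$ and $\rho/(1+\rho)$ is even with probability at least $1/2$. By Chebyshev's inequality, it is less than $q$ with probability at most $1/4$. Therefore
\begin{equation}\label{unbalance}
\ex(1+\varphi)^Q\geq\sum_{j\geq q,\ j\text{ even}}\binom Qj\rho^j\geq\frac14(1+\rho)^Q\geq1.
\end{equation}

Let $\alpha$ be the density of $A$ and let $S=\{\varphi\geq\rho/2\}$. For $t\in G^Q$, let $A_t=\bigcap_i(A-t_i)$ and let $\alpha_t$ be its density. Let $b_t$ be the probability that $a'-a\notin S$ for independent uniform $a,a'\in A_t$, with $b_t=0$ if $A_t$ is empty. We have
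\[\ex_t\,\id_{A_t}\circ\id_{A_t}=\alpha^{2Q}(1+\varphi)^Q.\]
Hence $Z=\ex_t\alpha_t^2$ equals $\alpha^{2Q}\ex(1+\varphi)^Q$, and~\eqref{unbalance} gives
\[\ex_t\alpha_t^2b_t\leq\alpha^{2Q}(1+\rho/2)^Q\leq4\exp(-Q\rho/3)Z\leq\rho Z/20.\]
So some $t$ satisfies $\alpha_t^2(1-10b_t/\rho)\geq Z/2$. For this $t$ we have $\alpha_t\geq\alpha^Q/2$ and $b_t\leq\rho/10$.

Theorem~\ref{periods} now gives a subspace $V$ of codimension $(qL/\delta)^{O(1)}$ such that $a'-a+z\in S$ with probability at least $1-\rho/5$, for uniform $a,a'\in A_t$ and $z\in V$. Thus
\[\ex_{a,a',z}\mu_A\circ\mu_A(a'-a+z)\geq(1+\rho/2)(1-\rho/5)\geq1+\rho/4>1+\delta.\]
The left-hand side is a weighted average of the means of $\mu_A$ on cosets of $V$. If $C_0$ is large enough, this contradicts the spreadness of $A$.
\end{proof}

We also need to trivialize multiaffine maps. A \emph{box of dimension $N$} in $G^m$ is a set $(x_1+W)\times\dots\times(x_m+W)$, where $W$ is a linear subspace of dimension $N$. The subspace is the same in all $m$ factors.

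\begin{lemma}\label{boxes}
For every $m\geq1$ there is $C$ such that the following holds whenever $w,N\geq1$ and $n\geq(2wN)^C$. For every multiaffine map $\Theta\colon G^m\to\F_p^w$, the set $G^m$ can be partitioned into boxes of dimension $N$ on each of which $\Theta$ is constant.
\end{lemma}

\begin{proof}
We first claim that if $n\geq2jMt^j$, then any $M$ given $j$-linear forms on $G$ vanish identically on $W^j$ for some common subspace $W$ of dimension $t$.

Suppose that independent vectors $z_1,\dots,z_l$ have been found whose span has this property, where $0\leq l<t$. We seek a non-zero $z$ in a complement of their span such that the forms vanish on all $j$-tuples from $\{z_1,\dots,z_l,z\}$. This imposes at most $Mt^j$ polynomial equations on $z$, each of degree at most $j$ and without constant term. There are $n-l>jMt^j$ variables, so Chevalley's theorem gives a non-zero solution. This proves the claim.

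Write $\Theta=\sum_{I\subseteq[m]}\Theta_I$, where $\Theta_I$ is multilinear in the variables indexed by $I$. Say that $\Theta$ has degree at most $j$ if $\Theta_I=0$ whenever $|I|>j$. Put $M=2^mw$, $n_0=N$ and $n_j=2jMn_{j-1}^j$. We prove by induction on $j$ that the partition exists if $\Theta$ has degree at most $j$ and $n\geq n_j$. The case $j=0$ is clear.

For $j\geq1$, the claim gives a subspace $W$ of dimension $n_{j-1}$ on which all $\Theta_I$ with $|I|=j$ vanish. Translating the variables does not change these top parts. Hence $\Theta$ has degree at most $j-1$ on every product of cosets of $W$, and we apply the inductive hypothesis to each such product. Since $n_m\leq(2wN)^{O(1)}$, the lemma follows.
\end{proof}

\section{Comparison in one direction}

In this section we treat a single direction. It is essential that the conclusion bounds the \emph{codimension} of the subspace.

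\begin{proposition}\label{linear}
Let $\varepsilon,\eta\in(0,1/2]$ and let $f,g,J,H\colon G\to[0,1]$. Suppose that
\begin{equation}\label{linearhyp}
\ex_{x,y}\big(f-(1+\varepsilon)g\big)(x)J(x+y)H(y)\geq\eta.
\end{equation}
Then there is an affine subspace $T$ of codimension at most $(\varepsilon^{-1}\log(1/\eta))^{O(1)}$ with $\ex_T(f-g)\geq\eta/4$.
\end{proposition}

By a \emph{pair} we mean two non-empty sets $A\subseteq T_1$ and $B\subseteq T_2$, where $T_1$ and $T_2$ are specified cosets of one subspace $V$. The \emph{codimension} of the pair is that of $V$. Its \emph{density} is the smaller of $|A|/|V|$ and $|B|/|V|$. The pair is \emph{$(\delta,r)$-spread} if $A$ is $(\delta,r)$-spread in $T_1$ and $B$ is $(\delta,r)$-spread in $T_2$.

\begin{lemma}\label{split}
Let $\delta\in(0,1/100]$, let $\theta\in(0,1/2]$ and let $r\geq1$ be an integer. Let $(A,B)$ be a pair of density at least $\beta>0$. Then $A\times B$ can be partitioned into a set of size at most $3\theta|A||B|$ and products $A'\times B'$ of pairs, in such a way that
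\begin{itemize}
\item[\textbf{(i)}] each $(A',B')$ has density at least $\theta^2\beta$;
\item[\textbf{(ii)}] the codimension of each $(A',B')$ exceeds that of $(A,B)$ by at most $(r\delta^{-1}\log(1/(\theta\beta)))^{O(1)}$;
\item[\textbf{(iii)}] the products of the pairs that are not $(\delta,r)$-spread have total size at most $|A||B|/8$.
\end{itemize}
\end{lemma}

\begin{proof}
Put $\xi=\theta\beta$. Let $X$ have relative density at least $\xi$ in an affine subspace $T$, and let $\delta'\in(0,1]$ and $r'\geq1$. As long as $X$ is not $(\delta',r')$-spread, we may pass to an affine subspace of codimension at most $r'$ in which its relative density is larger by a factor $1+\delta'$. This can happen at most $\log(1/\xi)/\delta'$ times. We remove the resulting spread piece from $X$ and start again in $T$.

In this way, any subset of $T$ is partitioned into a remainder of size less than $\xi|T|$ and a number of pieces. Each piece is $(\delta',r')$-spread, with relative density at least $\xi$, in an affine subspace of codimension at most $r'\log(1/\xi)/\delta'$ in $T$. We call this the $(\delta',r')$-decomposition.

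Put $R=\lceil r\log(1/\xi)/\delta\rceil$ and take the $(\delta/16,r+R)$-decomposition of $A$. Discard the remainder, whose size is at most $\theta|A|$. Let $A_i$ be the pieces, where $A_i$ has relative density $\alpha_i\geq\xi$ in a coset of $V_i$.

For each $i$, cut $B$ along the cosets of $V_i$ and take the $(\delta,r)$-decomposition in each coset. Discard the remainders, whose total size is at most $\theta|B|$. Let $B_{ij}$ be the pieces. Each is spread in a coset of a subspace $V_{ij}$ of codimension at most $R$ in $V_i$.

For each $i$ and $j$, cut $A_i$ along the cosets of $V_{ij}$. Discard the cosets in which its relative density is less than $\theta\alpha_i$; they contain at most $\theta|A_i|$ points of $A_i$. Pair each remaining part with $B_{ij}$. In total we have discarded at most $3\theta|A||B|$ elements, and \textbf{(i)} and \textbf{(ii)} hold.

Call a coset of $V_{ij}$ \emph{low} if the relative density of $A_i$ in it is less than $(1-\delta/2)\alpha_i$. All these relative densities are at most $(1+\delta/16)\alpha_i$, and their average over the coset of $V_i$ containing $A_i$ is $\alpha_i$. So at most one eighth of the cosets are low, and they contain at most $|A_i|/8$ points of $A_i$. In any other coset the part of $A_i$ is $(\delta,r)$-spread, because $A_i$ is $(\delta/16,r+R)$-spread and $1+\delta/16\leq(1+\delta)(1-\delta/2)$. This gives \textbf{(iii)}.
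\end{proof}

\begin{proof}[Proof of Proposition~\ref{linear}]
Put $F=f-(1+\varepsilon)g$, so that $F\leq1$. Define the \emph{value} of a pair $(A,B)$ to be $\ex_{a\in A,b\in B}F(a+b)$.

The left-hand side of~\eqref{linearhyp} is linear in $J$ and in $H$. We may therefore replace them in turn by indicator functions without decreasing it. Substituting $a=x+y$ and $b=-y$, we obtain a pair of codimension $0$ whose density and value are both at least $\eta$.

Set $\theta=\eta/24$, $t=\lceil\log(1/\eta)\rceil$, $L=\lceil\log(1/(\eta\theta^{2t}))\rceil$ and $\delta=\varepsilon/80$. Let $q$ be the least even integer with $q\geq L+1+\log(8/\eta)$, and let $r=\lceil(qL/\delta)^{C_0}\rceil$. Then $L$, $q$ and $r$ are at most $(\varepsilon^{-1}\log(1/\eta))^{O(1)}$.

\medskip
\noindent\textbf{Step 1. Finding a spread pair of large value.} Suppose that we have a pair of value $v\geq\eta$, and apply Lemma~\ref{split}. If some $(\delta,r)$-spread pair in the partition has value at least $\eta/2$, we stop.

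Otherwise, the spread pairs contribute at most $\eta/2$ to $v$ and the discarded set contributes at most $3\theta=\eta/8$. The other pairs then contribute at least $3v/8$, and by \textbf{(iii)} one of them has value at least $3v$. We continue with that pair.

Values never exceed $1$, so we stop within $t$ applications of the lemma. We obtain a $(\delta,r)$-spread pair $A\subseteq T_1$, $B\subseteq T_2$ of value at least $\eta/2$, density at least $2^{-L}$ and codimension $(\varepsilon^{-1}\log(1/\eta))^{O(1)}$.

\medskip
\noindent\textbf{Step 2. Using the mixing theorem.} Let $T=T_1+T_2$, and let $\nu$ be the density of the distribution of $a+b$ with respect to the uniform measure on $T$. Then $\nu\leq2^L$. Lemma~\ref{km} gives $\|\nu-1\|_{L^q(T)}\leq\varepsilon/8$, so $|\nu-1|\leq\varepsilon/4$ outside a proportion at most $2^{-q}$ of $T$. Hence
\[\ex_T\nu f\leq(1+\varepsilon/4)\ex_Tf+2^{L-q},\qquad\ex_T\nu g\geq(1-\varepsilon/4)\ex_Tg-2^{-q}.\]
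Since $(1+\varepsilon)(1-\varepsilon/4)\geq1+\varepsilon/4$, it follows that
\[\frac\eta2\leq\ex_T\nu F\leq(1+\varepsilon/4)\ex_T(f-g)+2^{L+1-q}.\]
The last term is at most $\eta/8$, so $\ex_T(f-g)\geq\eta/4$.
\end{proof}

\section{Large spectra of products of translates}

We next show that large Fourier coefficients of a product of translates depend on the shifts in a multiaffine way. We have to treat a whole tuple of frequencies at once, since treating them one after another would compound the losses.

\begin{proposition}\label{spectra}
Let $s\geq0$, let $U_\omega\colon G\to[-1,1]$ for $\omega\in\{0,1\}^s$, and for $h\in G^s$ put
\[\Phi_h(x)=\prod_{\omega\in\{0,1\}^s}U_\omega(x+\omega\cdot h).\]
Let $\sigma\in(0,1/2]$ and let $X\subseteq G^s$ have density at least $\sigma$. Suppose that $\gamma=(\gamma_1,\dots,\gamma_w)\colon X\to G^w$ satisfies
\[\prod_{l\in[w]}\big|\widehat{\Phi_h}(\gamma_l(h))\big|\geq\sigma\qquad\text{for all }h\in X.\]
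Then $\gamma$ agrees with a multiaffine map $\Psi\colon G^s\to G^w$ on a subset of $X$ of density at least $2^{-(2\log(1/\sigma))^{O(1)}}$ in $G^s$. The implicit constant does not depend on $w$.
\end{proposition}

\begin{proof}
The case $s=0$ is trivial. Let $s\geq1$ and $i\in[s]$. Fix all coordinates of $h$ other than $y=h_i$, and regard $\Phi$ and $\gamma$ as depending on $y$. Then $\Phi_y(x)=U(x)V(x+y)$ for some $U,V\colon G\to[-1,1]$.

Let $Y\subseteq G$ be a set of density $\tau$ such that the points $h$ corresponding to $y\in Y$ lie in $X$. For $z\in G$, define
\[M_z(y)=\ex_xU(x)U(x+z)V(x+y)V(x+z+y).\]
By Parseval's identity and the Cauchy--Schwarz inequality, $\sum_\xi|\widehat{M_z}(\xi)|\leq1$. The same bound therefore holds for any product of such functions. Moreover, $|\widehat{\Phi_y}(\xi)|^2=\ex_ze(\xi\cdot z)M_z(y)$.

For $\mathbf z=(z_1,\dots,z_w)\in G^w$, put $c_{\mathbf z}(y)=\id_Y(y)e\big(\sum_l\gamma_l(y)\cdot z_l\big)$. Then
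\[\tau\sigma^2\leq\ex_{\mathbf z}\ex_yc_{\mathbf z}(y)\prod_{l\in[w]}M_{z_l}(y)\leq\ex_{\mathbf z}\max_\xi|\widehat{c_{\mathbf z}}(\xi)|\leq\Big(\ex_{\mathbf z}\sum_\xi|\widehat{c_{\mathbf z}}(\xi)|^4\Big)^{1/4}.\]
By orthogonality in $\mathbf z$, the expression in the last brackets is exactly the proportion of triples $(y,a,b)$ counted in Theorem~\ref{pfr}, for the map $\gamma\colon Y\to G^w$. So $\gamma$ agrees with an affine map on a subset of $Y$ of density at least $(\tau\sigma)^{O(1)}$.

Now let $X'\subseteq X$ have density $\tau'$. At least a proportion $\tau'/2$ of the fibres in direction $i$ meet $X'$ in relative density at least $\tau'/2$. Apply the previous paragraph in each of these fibres. We obtain a subset of $X'$ of density at least $(\tau'\sigma)^{O(1)}$ on which $\gamma$ respects all additive quadruples in direction $i$.

This property is inherited by subsets. Performing the step for $i=1,\dots,s$ in turn, we find a subset of $X$ of density at least $\sigma^{O(1)}$ on which $\gamma$ is a Freiman multihomomorphism. Theorem~\ref{multihom} completes the proof.
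\end{proof}

\section{Proof of the comparison theorem}

A \emph{test of order $m$} on $G$ is a linear functional of the form
\[\Lambda(F)=\ex_{x\in G,\,h\in G^m}H(h)F(x)\prod_{\omega\in\{0,1\}^m\setminus\{0\}}J_\omega(x+\omega\cdot h),\]
where $H$ and all $J_\omega$ take values in $[0,1]$. A test of order $0$ is a multiple of the mean, with coefficient in $[0,1]$. The next proposition lowers the order by one.

\begin{proposition}\label{descent}
For every $m\geq1$ there is $C=C(m,p)$ with the following property. Let $\varepsilon,\eta\in(0,1/2]$, put $K=(\varepsilon^{-1}\log(1/\eta))^C$, and suppose that $N\geq1$ and $n\geq(NK)^C$. Let $f,g\colon G\to[0,1]$, and let $\Lambda$ be a test of order $m$ with $\Lambda(f-(1+\varepsilon)g)\geq\eta$. Then there are a linear subspace $W$ of dimension $N$, a point $x_0\in G$ and a test $\Lambda'$ of order $m-1$ on $W$ such that
\[\Lambda'\big((f-g)(x_0+\cdot)\big)\geq2^{-K}.\]
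\end{proposition}

\begin{proof}
Write the directions as $(h,y)$, with $h\in G^{m-1}$ and $y\in G$. In this proof $\omega$ ranges over $\{0,1\}^{m-1}$. Put
\[P_h(x)=\prod_{\omega\neq0}J_{(\omega,0)}(x+\omega\cdot h),\qquad J'_h(x)=\prod_\omega J_{(\omega,1)}(x+\omega\cdot h),\qquad\Phi_h=(f-g)P_h.\]

\noindent\textbf{Step 1. Removing the last direction.} The hypothesis says that the average over $h$ of
\[\ex_{x,y}\big(fP_h-(1+\varepsilon)gP_h\big)(x)J'_h(x+y)H(h,y)\]
is at least $\eta$. This quantity is at most $1$, so it is at least $\eta/2$ for all $h$ in a set $X$ of density at least $\eta/2$. By Proposition~\ref{linear}, there is a positive integer $w\leq(\varepsilon^{-1}\log(1/\eta))^{O(1)}$ such that each $h\in X$ has a subspace $R_h\leq G$ of dimension at most $w$ and a point $t_h$ with
\begin{equation}\label{coset}
\sum_{\xi\in R_h}\widehat{\Phi_h}(\xi)e(\xi\cdot t_h)=\ex_{t_h+R_h^\perp}\Phi_h\geq\frac\eta8.
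\end{equation}

\noindent\textbf{Step 2. Passing to large frequencies.} Let $\kappa=p^{-w}\eta/16$, and call $\xi\in R_h$ \emph{large} if $|\widehat{\Phi_h}(\xi)|\geq\kappa$. By~\eqref{coset}, there is at least one large frequency. Let $R'_h$ be the span of the large frequencies. Choose large frequencies $\gamma_1(h),\dots,\gamma_w(h)$ that span $R'_h$, allowing repetitions.

The terms of~\eqref{coset} with $\xi\notin R'_h$ have total modulus at most $\eta/16$. Hence $\Phi_h$ has mean at least $\eta/16$ on
\[t_h+(R'_h)^\perp=\{x\in G:\gamma_l(h)\cdot x=a_l(h)\text{ for all }l\in[w]\},\]
where $a_l(h)=\gamma_l(h)\cdot t_h$. This set has density at least $p^{-w}$.

\medskip
\noindent\textbf{Step 3. Making the frequencies multiaffine.} Apply Proposition~\ref{spectra} with $s=m-1$, $\sigma=\kappa^w$, $U_0=f-g$ and $U_\omega=J_{(\omega,0)}$ for $\omega\neq0$. Note that $\log(1/\sigma)\leq(\varepsilon^{-1}\log(1/\eta))^{O(1)}$. We obtain a multiaffine map $\Psi=(\Psi_1,\dots,\Psi_w)$ that agrees with $\gamma$ on a subset of $X$.

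By the pigeonhole principle, the vector $(a_l(h))_{l\in[w]}$ takes a fixed value $a$ on a proportion at least $p^{-w}$ of this subset. Let $X'$ be the resulting set. The map
\[\Theta(x,h)=\big(\Psi_l(h)\cdot x\big)_{l\in[w]}\]
is multiaffine on $G^m$. If $C$ is large enough, then Step 2 gives
\begin{equation}\label{variety}
\ex_{x,h}\id_{X'}(h)\,\id\big(\Theta(x,h)=a\big)\,\Phi_h(x)\geq\frac{|X'|}{|G|^{m-1}}\cdot p^{-w}\cdot\frac\eta{16}\geq2^{-K}.
\end{equation}

\noindent\textbf{Step 4. Localizing.} By Lemma~\ref{boxes}, we may partition $G^m$ into boxes of dimension $N$ on which $\Theta$ is constant. The integrand in~\eqref{variety} has mean at least $2^{-K}$ on one of the boxes, and on this box we must have $\Theta=a$. Write the box as $(x_0+W)\times(h_0+W^{m-1})$, where $h_0\in G^{m-1}$. Then
\[\ex_{u\in W,\,v\in W^{m-1}}\id_{X'}(h_0+v)\,(f-g)(x_0+u)\prod_{\omega\neq0}J_{(\omega,0)}\big(x_0+\omega\cdot h_0+u+\omega\cdot v\big)\geq2^{-K}.\]
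The left-hand side is a test of order $m-1$ on $W$, applied to $(f-g)(x_0+\cdot)$.
\end{proof}

We now obtain the form of the comparison theorem that is used in the applications.

\begin{proposition}\label{onevertex}
For every $m\geq0$ there is $C_m=C_m(p)$ such that the following holds whenever $N\geq1$, $\varepsilon,\eta\in(0,1/2]$ and $n\geq(2N\varepsilon^{-1}\log(1/\eta))^{C_m}$. If $f,g\colon G\to[0,1]$ satisfy $f\preceq_Ng$, then every test $\Lambda$ of order $m$ satisfies
\[\Lambda(f)\leq(1+\varepsilon)\Lambda(g)+\eta.\]
\end{proposition}

\begin{proof}
We use induction on $m$. For $m=0$, partition $G$ into affine subspaces of dimension $N$ to see that $\ex_Gf\leq\ex_Gg$.

Let $m\geq1$, and suppose that the inequality fails. Put $\varepsilon'=\varepsilon/3$, so that $(1+\varepsilon')^2\leq1+\varepsilon$. The functions $\tilde f=f/2$ and $\tilde g=(1+\varepsilon')g/2$ take values in $[0,1]$, and
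\[\Lambda(\tilde f-(1+\varepsilon')\tilde g)\geq\eta/2.\]
Let $K$ be given by Proposition~\ref{descent} for the parameters $\varepsilon'$ and $\eta/2$, and put $N'=\lceil(2NK/\varepsilon')^{C_{m-1}}\rceil$. If $C_m$ is large enough, that proposition applies with dimension $N'$. It gives an affine subspace of dimension $N'$ and a test $\Lambda'$ of order $m-1$ on it with
\[\Lambda'(f)-(1+\varepsilon')\Lambda'(g)\geq2\cdot2^{-K}.\]
The relation $f\preceq_Ng$ still holds on this affine subspace. This contradicts the inductive hypothesis with parameters $\varepsilon'$ and $2^{-K}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{comparison}]
Fix $\omega\in\{0,1\}^m$. The substitution $x'=x+\omega\cdot h$, $h'_i=(-1)^{\omega_i}h_i$ moves the vertex $\omega$ to the origin of the cube. So the inner product, as a functional of its entry at $\omega$, is a test of order $m$.

Replace $f_\omega$ by $g_\omega$ one vertex at a time, using Proposition~\ref{onevertex} with parameters $2^{-m-1}\varepsilon$ and $2^{-m-1}\eta$. The multiplicative errors combine to at most $\exp(\varepsilon/2)\leq1+\varepsilon$. The additive errors combine to at most $(1+\varepsilon)\eta/2\leq\eta$.
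\end{proof}

\section{Proofs of the Erd\H{o}s--Hajnal theorems}

\begin{proof}[Proof of Theorem~\ref{counting}]
We may assume that every $\beta_v$ is positive, and that it equals the minimum density of $A_v$ in an affine subspace of dimension $N$. Then $\beta_v\geq2^{-N}$, and the constant function $\beta_v$ satisfies $\beta_v\preceq_N\id_{A_v}$.

Let $M=2^k-1$. List the non-zero vectors of $\F_2^k$ as $v_1,\dots,v_M$, so that the position of the last non-zero coordinate does not decrease along the list. Let $\pi_i$ be the probability that $\phi(v_l)\in A_{v_l}$ for all $l\leq i$, with $\pi_0=1$. Put $\varepsilon'=\varepsilon/(2M)$ and $\eta=\varepsilon'2^{-NM-1}$.

Fix $i$, and let the last non-zero coordinate of $v_i$ be in position $j$. The vectors $x=\phi(v_i)$ and $h_l=\phi(e_l)$, for $l<j$, are independent and uniform. Each vector that precedes $v_i$ in the list is of one of two types.
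\begin{itemize}
\item It lies in the span of $e_1,\dots,e_{j-1}$. Then its condition depends only on $h$.
\item It is $v_i$ plus a non-zero vector of that span. Then its image is $x+\omega\cdot h$ for some non-zero $\omega\in\{0,1\}^{j-1}$.
\end{itemize}
Hence there is a test $\Lambda$ of order $j-1$ with $\Lambda(1)=\pi_{i-1}$ and $\Lambda(\id_{A_{v_i}})=\pi_i$. Proposition~\ref{onevertex} applies if $C$ is large enough, and it gives
\[\beta_{v_i}\pi_{i-1}\leq(1+\varepsilon')\pi_i+\eta.\]

Suppose inductively that $\pi_{i-1}\geq(1-2\varepsilon')^{i-1}\prod_{l<i}\beta_{v_l}$. Then $\beta_{v_i}\pi_{i-1}\geq2^{-NM-1}$, so $\eta\leq\varepsilon'\beta_{v_i}\pi_{i-1}$. It follows that $\pi_i\geq(1-2\varepsilon')\beta_{v_i}\pi_{i-1}$, which continues the induction. Since $(1-2\varepsilon')^M\geq1-\varepsilon$, the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $C$ be given by Theorem~\ref{counting}, put $c=1/(2C)$ and $N=\lceil n^c\rceil+1$, and let $n$ be large enough that $n\geq(4N)^C$. Define
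\[A_v=\{x\neq0:\chi(x)=\chi_0(v)\}.\]
Suppose that every $A_v$ meets every affine subspace of dimension $N$. Theorem~\ref{counting}, with $\beta_v=2^{-N}$ and $\varepsilon=1/2$, gives a linear map $\phi$ with $\phi(v)\in A_v$ for all $v\neq0$. This map is injective, because no $A_v$ contains $0$, and that contradicts the hypothesis.

So some affine subspace of dimension $N$ is disjoint from some $A_v$. Let $W$ be an affine hyperplane of it that does not contain $0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{boolean}]
Colour $\F_2^{m+1}\setminus\{0\}$ by $\chi_0(\omega,1)=P(\omega)$ for all $\omega$, and $\chi_0(\omega,0)=P(0)$ for $\omega\neq0$. A linear copy of $\chi_0$ in $f$ would restrict to an affine copy of $P$. By Theorem~\ref{main}, $f$ misses one of its two possible values on an affine subspace of dimension at least $n^c$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{vc}]
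Let $S$ be the set of points that lie in no $N$-dimensional affine subspace contained in $A$ or disjoint from $A$. Suppose that $S$ has density $\sigma>p^{-N}$. An affine subspace of dimension $N$ that meets $S$ also meets both $A$ and $G\setminus A$. Therefore
\begin{equation}\label{Sdominated}
p^{-N}\id_S\preceq_N\id_A\qquad\text{and}\qquad p^{-N}\id_S\preceq_N\id_{G\setminus A}.
\end{equation}

\noindent\textbf{Step 1. Choosing a pattern and a weight.} Put $D=d^k$. For an array $a=(a_{i,l})\in G^{[k]\times[d]}$ and $j\in[d]^k$, write $a(j)=a_{1,j_1}+\dots+a_{k,j_k}$. Applying Jensen's inequality once for each $i\in[k]$ gives
\[\ex_a\ex_b\prod_{j\in[d]^k}\id_S(b+a(j))\geq\sigma^D.\]
So the inner average is at least $\sigma^D/2$ for a set of arrays of density at least $\sigma^D/2$.

By hypothesis, each array has a set $E\subseteq[d]^k$ which is not realized by any $b$. There are $2^D$ choices for $E$. Hence there are a single $E$ and a set $\mathcal B$ of arrays, none of which realizes $E$, such that
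\[\ex_{a,b}\id_{\mathcal B}(a)\prod_{j\in[d]^k}\id_S(b+a(j))\geq\pi,\qquad\text{where }\pi=2^{-D-2}p^{-2ND}.\]

\noindent\textbf{Step 2. Replacing the factors.} We replace the $D$ factors one at a time. The factor with index $j$ becomes $\id_A$ if $j\in E$, and $\id_{G\setminus A}$ otherwise. Let $\Pi_t$ be the average after $t$ replacements. Then $\Pi_0\geq\pi$ and $\Pi_D=0$.

Consider the step at which the factor with index $j$ is replaced. Fix all $a_{i,l}$ with $l\neq j_i$, and change variables to $x=b+a(j)$ and $h_i=-a_{i,j_i}$. For any $j'\neq j$,
\[b+a(j')=x+\omega\cdot h+\sum_{i:\,j'_i\neq j_i}a_{i,j'_i},\]
where $\omega\neq0$ is the indicator vector of $\{i:j'_i\neq j_i\}$. The last sum is fixed, and $\id_{\mathcal B}(a)$ is now a function of $h$. Grouping the factors according to $\omega$, we see that the average is a test of order $k$ applied to the factor with index $j$.

Put $\eta=\frac12\pi(p^{-N}/3)^D$. Then $\log(1/\eta)=O(d^kN)$, so Proposition~\ref{onevertex} applies with $\varepsilon=1/2$ if $C$ is large enough. Using~\eqref{Sdominated} and averaging over the fixed variables, we get
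\[p^{-N}\Pi_{t-1}\leq\tfrac32\Pi_t+\eta.\]
By induction, $\Pi_t\geq\pi(p^{-N}/3)^t$ for all $t\leq D$. This contradicts $\Pi_D=0$.
\end{proof}

\section{Concluding remarks}

Theorem~\ref{vc} strengthens Corollary~\ref{boolean}. Suppose that $A\subseteq\F_2^n$ has $\VC_m$-dimension at least $2$. The $2^m$ sums $a(j)$ in the definition are then distinct, so they form an affine subspace of dimension $m$, and its translates carry every Boolean pattern. Hence if $f$ omits a pattern on $\F_2^m$, then $f^{-1}(1)$ has $\VC_m$-dimension less than $2$. It follows that, for large $n$ and some $c=c(m)>0$, all but a proportion $2^{-n^c}$ of the points lie in an affine subspace of dimension at least $n^c$ on which $f$ is constant. The exceptional set is necessary, as the indicator function of a point shows.

The exponent in Corollary~\ref{boolean} has to tend to $0$ with $m$. Let $m\geq3$, and let $f$ be a uniformly random polynomial of degree at most $m-1$. It omits the indicator function of a point of $\F_2^m$, which has degree $m$. It is constant on a given affine subspace of dimension $t$ with probability at most $2^{1-\binom t{m-1}}$, and there are at most $2^{n(t+1)}$ such subspaces. So $c(m)\leq1/(m-2)$. Our argument gives a much smaller exponent.

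\begin{question}
Does Corollary~\ref{boolean} hold with $c(m)=\Omega(1/m)$?
\end{question}

Two limitations of the method should be stated. First, it produces an affine subspace in Theorem~\ref{main}. In projective language, this is a flat with a hyperplane removed, while the conjecture of~\cite{Chun} asks for a whole flat. To build an $N$-dimensional linear subspace from affine ones, it seems necessary to apply the theorem about $N$ times in succession. Each of our applications replaces the dimension by a power of it, which is too costly.

Second, the proof of Theorem~\ref{counting} uses the fact that the points of an affine subspace over $\F_2$ form a cube. Over a larger field a subspace contains progressions $x,x+h,x+2h$, and these do not give tests in our sense. This is why Theorem~\ref{vc} is confined to patterns of product type.

\begin{question}
Let $p$ be odd, and suppose that $f\colon\F_p^n\to\{0,1\}$ omits a fixed pattern $\F_p^m\to\{0,1\}$. Must $f$ be constant on an affine subspace of dimension $n^{\Omega(1)}$?
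\end{question}

\end{document}
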